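\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\tw}{tw}
\newcommand{\oT}{\overline{\Teich(S)}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\ep}{\epsilon}
\newcommand{\bn}{\mathbf n}
\newcommand{\pin}{\mathsf m}

\numberwithin{equation}{section}

\begin{document}

\title{Counting closed Weil-Petersson geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the topological entropy of the Weil-Petersson geodesic flow on the $\ep$--thick part of moduli space is asymptotic to $\kappa\log(1/\ep)$. Here $\kappa$ is the largest rate at which a path can pinch curves, and it is comparable to the square root of the dimension. For fixed $L$, we show that the number of $\ep$--thick closed geodesics of length at most $L$ is comparable to $\ep^{-k}$, for an integer $k=\kappa L+O(1)$ which also governs the order type of the length spectrum below $L$. We also obtain a Dehn filling formula for the lengths of closed geodesics.
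\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%

Let $S$ be an oriented surface of finite type whose Teichm\"uller space $\Teich(S)$ has complex dimension $\xi\geq1$, and let $\Mod(S)$ be its mapping class group. In both the Teichm\"uller metric and the Weil-Petersson (WP) metric, a pseudo-Anosov conjugacy class determines a closed geodesic in the moduli space $\cM(S)$. For the Teichm\"uller metric the growth of these geodesics is well understood. When $S$ is closed, about $e^{2\xi L}/(2\xi L)$ of them have length at most $L$ \cite{EM}, and the entropy of the geodesic flow on compact invariant sets has supremum $2\xi$ \cite{Ham}. The WP metric behaves very differently: it has infinitely many closed geodesics of bounded length; see \cite[\S1]{BB}. A count must therefore involve a second parameter, the thickness of the geodesic.

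Pollicott, Weiss and Wolpert \cite{PWW} found exponentially many closed WP geodesics when $\xi=1$. In \cite{BMM}, Brock, Masur and Minsky proved that compact invariant sets of the WP flow have arbitrarily large entropy, and arbitrarily large exponential growth rates of closed orbits. Their theorem leaves open how these quantities depend on the thickness. In another direction, Brock and Minsky have announced that the extended WP length spectrum is well ordered with order type $\omega^\omega$ (see \cite[\S1]{BB}), like the set of volumes of hyperbolic $3$--manifolds \cite{Thu}.

In this paper we determine the dependence on the thickness, both when the length tends to infinity and when it is bounded. Let $N(L,\ep)$ be the number of closed WP geodesics of length at most $L$ that stay in the {\em $\ep$--thick part}, where no curve is shorter than $\ep$. Let $h(\ep)$ be the topological entropy of the WP flow on the compact set of orbits that are $\ep$--thick for all time. We say that a path in the WP completion {\em pinches} a curve if the curve has length zero somewhere on the path, and we write $\pin(L)$ for the largest number of distinct curves pinched by a path of length at most $L$. This function is finite and subadditive, and we define the {\em pinching rate} of $S$ by
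\[ \kappa=\lim_{L\to\infty}\frac{\pin(L)}{L}=\inf_{L>0}\frac{\pin(L)}{L}. \]
The first theorem is the sharp form of the theorem of Brock, Masur and Minsky.

\begin{thm}\label{thm:entropy}
As $\ep\to0$, each of the quantities
\[ h(\ep),\qquad \liminf_{L\to\infty}\frac{\log N(L,\ep)}{L},\qquad \limsup_{L\to\infty}\frac{\log N(L,\ep)}{L} \]
is asymptotic to $\kappa\log(1/\ep)$. Moreover, $\sqrt\xi/14\leq\kappa\leq\sqrt\xi/6$.
\end{thm}

When the length is bounded the growth is polynomial, and its degree can be read from the length spectrum.

\begin{thm}\label{thm:bounded}
There is a constant $C=C(S)$ with the following property. For every $L$ such that $\cM(S)$ has a closed geodesic of length at most $L$, there is an integer $k=k(L)\geq0$ with $\kappa L-C\leq k\leq\kappa L$ such that:
\begin{enumerate}[(1)]
\item $N(L,\ep)\asymp\ep^{-k}$ as $\ep\to0$, with constants depending on $L$;
\item the lengths at most $L$ of closed geodesics have finite multiplicities, and form a well ordered set whose order type is at least $\omega^k$ and less than $\omega^{k+1}$.
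\end{enumerate}
\end{thm}

In particular the whole spectrum has order type $\omega^\omega$. This consequence, and the well ordering, are the content of the announcement of Brock and Minsky. We know of no published proof, and we do not use their result.

Both theorems come from a description of closed geodesics as Dehn fillings of {\em closed billiards}, which are periodic paths that reflect off the completion strata (Definition~\ref{def:billiard}). Suppose that in one period a closed billiard $b$ has length $|b|$ and monodromy $\phi\in\Mod(S)$, and reflects off the strata of curves $\alpha_1,\ldots,\alpha_k$ with normal speeds $a_1,\ldots,a_k>0$. Set $f_\bn=D_{\alpha_1}^{n_1}\cdots D_{\alpha_k}^{n_k}\phi$, where $D_\alpha$ is the Dehn twist about $\alpha$. The following is a WP counterpart of the volume formula of Neumann and Zagier \cite{NZ}.

\begin{thm}\label{thm:formula}
Let $\lambda=\sqrt\pi\,\Gamma(5/6)/\Gamma(1/3)$. As $\min_i|n_i|\to\infty$, the class $f_\bn$ is pseudo-Anosov, and its WP translation length is
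\[ \|f_\bn\|=|b|-\big(4\pi\lambda^{3/2}+o(1)\big)\sum_{i=1}^k\frac{a_i}{\sqrt{|n_i|}}. \]
\end{thm}

The main idea is taken from the work of Brock, Leininger, Modami and Rafi on limit sets \cite[\S\S4--5]{BLMR}. For a particular curve $\alpha$ and a rotation $\rho$ of a punctured sphere, they show that the axes of $D_\alpha^e\rho$ approach a broken geodesic with corners on the strata, found by minimizing length. They then construct a ray by choosing a different large twist at each corner. We do this for an arbitrary closed billiard and count the choices: in the $\ep$--thick part each reflection offers about $1/\ep$ of them. We then show that, to leading order, there is no other source of growth. Broken geodesic limits go back to Wolpert \cite[Proposition 23]{Wol03}, and Yamada \cite{Yam} unfolds such paths in a Coxeter complex.

\subsection{Outline of the paper}
Section~\ref{sec:background} collects what we need about the WP completion, and states two estimates for geodesics near a stratum whose proofs are in the appendix. In Section~\ref{sec:billiards} we estimate the pinching rate and construct closed billiards that nearly realize it. In Section~\ref{sec:limits} we show that closed billiards are exactly the limits of closed geodesics of bounded length, and prove Theorem~\ref{thm:formula}. Theorem~\ref{thm:bounded} is proved in Section~\ref{sec:bounded}, and Theorem~\ref{thm:entropy} in Section~\ref{sec:entropy}.

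%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background}\label{sec:background}
%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{notation}
Curves are essential, simple and closed, and are taken up to isotopy. A multicurve may be empty. For a multicurve $\sigma$, the group generated by the twists $D_\alpha$, $\alpha\in\sigma$, is $\tw(\sigma)$, and the {\em exponents} of $\prod D_\alpha^{n_\alpha}$ are the integers $n_\alpha$. We write $A\asymp B$ if $A/B$ is bounded above and below by positive constants. The letter $C$ denotes a constant that may change from line to line. Geodesics have unit speed unless we say otherwise.
\end{notation}

\subsection{The Weil-Petersson completion}
We refer to \cite{DW,Wol03} for the following facts, and to \cite{BH} for $\CAT(0)$ geometry. The WP metric has negative sectional curvature. Its completion $(\oT,d)$ is a $\CAT(0)$ space, and the quotient by $\Mod(S)$ is compact. The completion is the union of strata $\cS(\sigma)$, where $\cS(\sigma)$ consists of the surfaces with nodes along $\sigma$, and is the metric product of the Teichm\"uller spaces of the components of $S\setminus\sigma$. We write $\sigma(p)$ for the multicurve with $p\in\cS(\sigma(p))$. By {\em non-refraction}, the interior of the geodesic $[p,q]$ lies in $\cS(\sigma(p)\cap\sigma(q))$.

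Every mapping class $f$ has a fixed point or an axis in $\oT$, and we denote its translation length by $\|f\|$. The class is pseudo-Anosov exactly when it has an axis in $\Teich(S)$, and then the axis is unique. By a {\em closed geodesic} we mean a pseudo-Anosov conjugacy class. Thus closed geodesics are oriented and need not be primitive.

For a curve $\alpha$ with length function $\ell_\alpha$, set
\[ H_\alpha=\overline{\cS(\alpha)}=\{\ell_\alpha=0\},\qquad x_\alpha=\sqrt{2\pi\ell_\alpha}. \]
The set $H_\alpha$ is closed and convex, and $D_\alpha$ fixes it pointwise. By \cite[Corollary 4.10]{Wol08} we have
\begin{equation}\label{eq:distance}
d(X,H_\alpha)\leq x_\alpha(X),
\end{equation}
and the ratio of the two sides tends to $1$ as $x_\alpha\to0$. When $\sigma(p)$ is a pants decomposition, the tangent cone at $p$ is the Euclidean orthant $\mathbb R_{\geq0}^{\sigma(p)}$, and the directions into $H_\alpha$ lie in the face where the $\alpha$--coordinate vanishes \cite[\S1.3]{Wol08}.

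\subsection{Length functions}
Along geodesics $\ell_\alpha$ is strictly convex and $x_\alpha$ is convex. Where $x_\alpha\leq1$, the gradient $\nabla x_\alpha$ is uniformly bounded and
\[ \nabla_V\nabla x_\alpha=\frac3{x_\alpha}\langle J\nabla x_\alpha,V\rangle J\nabla x_\alpha+O(x_\alpha^3|V|), \]
with a uniform constant; here $J$ is the complex structure, which is parallel. See \cite[\S1.2]{Wol08}. For a geodesic $c$ in $\Teich(S)$, put $x=x_\alpha\circ c$, $u=\dot x$ and $v=\langle J\nabla x_\alpha,\dot c\rangle$. Then
\begin{equation}\label{eq:ode}
\dot u=\frac{3v^2}{x}+O(x^3),\qquad \dot v=-\frac{3uv}{x}+O(x^3).
\end{equation}
Let $E=x^2+u^2+v^2$. By (\ref{eq:ode}) we can fix $x_0\in(0,1)$ so that, wherever $x\leq x_0$,
\begin{equation}\label{eq:energy}
\Big|\frac{d}{dt}(u^2+v^2)\Big|\leq C,\qquad |\dot E|\leq CE,\qquad \frac{d^2}{dt^2}x^2\geq2E-3x^2.
\end{equation}
By the collar lemma \cite{Bus}, the curves with $x_\alpha(X)\leq x_0$ are pairwise disjoint.

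\subsection{The horn}
Let $\mathbb V$ be the completion of $(0,\infty)\times\mathbb R$ with the metric
\[ dx^2+\Big(\frac{x^3}{4\pi^2}\Big)^2d\theta^2. \]
This is a $\CAT(0)$ space \cite{DW} with one added point, the {\em tip}. The map $(x,\theta)\mapsto(x/m,m^2\theta)$ divides distances by $m$. By Clairaut's relation, a geodesic on which $x$ has minimum $1$, at time $0$, has $x=\mathsf X(s)$, where
\begin{equation}\label{eq:profile}
(\mathsf X')^2=1-\mathsf X^{-6},\qquad |\theta'|=4\pi^2\mathsf X^{-6}.
\end{equation}
Hence $\int_{\mathbb R}\mathsf X^{-6}ds=\frac13B(\frac56,\frac12)=\lambda$. Since $(\mathsf X\mathsf X')'=1+2\mathsf X^{-6}$, the difference $\mathsf X(s)-|s|$ decreases to $\lambda$ as $|s|\to\infty$.

Now scale. A geodesic segment with interior minimum $m$, whose endpoints have first coordinates $x,x'\gg m$, changes $\theta$ by $(4\pi^2\lambda+o(1))/m^2$ and has length $x+x'-(2\lambda+o(1))m$. Solving for $m$ by the intermediate value theorem gives
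\begin{equation}\label{eq:horn}
d_{\mathbb V}\big((x,\theta),(x',\theta')\big)=x+x'-\frac{4\pi\lambda^{3/2}+o(1)}{\sqrt{|\theta-\theta'|}}
\end{equation}
as $|\theta-\theta'|\min\{x,x'\}^2\to\infty$.

\subsection{Charts}
The next theorem summarizes the local structure of the completion. Part (3) is \cite[Corollary 4]{Wol03} together with (\ref{eq:distance}) and the sentence following it. The coordinates come from the plumbing parameters $t_\alpha$ by $\hat x_\alpha=2\pi^{3/2}(-\log|t_\alpha|)^{-1/2}$ and $\theta_\alpha=\pm\arg t_\alpha/2\pi$.

\begin{thm}\label{thm:charts}
Every sufficiently small closed ball $U$ about a point $p\in\oT$ has the following properties.
\begin{enumerate}[(1)]
\item On $U$ we have $x_\alpha\leq x_0$ for $\alpha\in\sigma(p)$, and the lengths of all other curves have a common positive lower bound.
\item If $gU$ meets $U$ then $gp=p$. The group $\tw(\sigma(p))$ has finite index in the stabilizer of $p$.
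\item A neighborhood of $U$ is identified with an open subset of the product of a Euclidean space and one horn $(\hat x_\alpha,\theta_\alpha)$ for each $\alpha\in\sigma(p)$. The twist $D_\alpha$ acts by $\theta_\alpha\mapsto\theta_\alpha+1$. The ratio of the WP metric tensor to the product metric tensor, and the ratios $\hat x_\alpha/x_\alpha$, are bounded above and below on $U$ and tend to $1$ at $p$.
\end{enumerate}
\end{thm}

We call such a ball a {\em chart}. Along a unit speed path in $U\cap\Teich(S)$, part (3) gives
\begin{equation}\label{eq:theta}
|\dot\theta_\alpha|\leq Cx_\alpha^{-3}.
\end{equation}
The {\em sector} of $U$ is the set $\Sigma(U)$ of points of $U\cap\Teich(S)$ at which every $\theta_\alpha$ lies in $[0,1]$. It has compact closure in $\oT$.

\begin{lem}\label{lem:sectors}
For two charts $U$ and $U'$, only finitely many $g\in\Mod(S)$ satisfy $g\Sigma(U)\cap\Sigma(U')\neq\emptyset$.
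\end{lem}
\begin{proof}
Suppose that $X_i\in\Sigma(U)$ and $g_iX_i\in\Sigma(U')$, with the $g_i$ distinct. We may assume that $X_i\to q$ and $g_iX_i\to q'$. By Theorem~\ref{thm:charts}(2), after passing to a subsequence $g_i=gT_i$ with $gq=q'$ and $T_i\in\tw(\sigma(q))$. Near $q$, the quotient of $\oT$ by $\tw(\sigma(q))$ is a complex manifold, in which $t_\alpha$ and $t'_{g\alpha}\circ g$ are defining functions of the same smooth divisor for each $\alpha\in\sigma(q)$; see \cite{HK}. Their ratio is holomorphic and nonzero, so $\theta_\alpha-\theta'_{g\alpha}\circ g$ is bounded near $q$. Evaluating at $T_iX_i\to q$ shows that the exponents of $T_i$ are bounded, a contradiction.
\end{proof}

\subsection{Geodesics near a stratum}
The following two results relate the twisting about a curve to its least length. They are proved in the appendix.

\begin{thm}\label{thm:near}
Let $U$ be a chart at $p$ and let $\alpha\in\sigma(p)$. Let $c_i$ be geodesic segments in $U\cap\Teich(S)$ with $c_i(0)\to p$, whose domains converge to an interval containing $0$ in its interior. Suppose that $x_\alpha\circ c_i$ converges uniformly to a function $x$ that is not identically zero. Then there is $a>0$ such that $x(t)\geq a|t|$ for all $t$, and $x(t)/|t|\to a$ as $t\to0$.

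Furthermore, let $m_i$ be the minimum of $x_\alpha\circ c_i$, attained at $t_i$, and let $\Theta_i$ be the change in $\theta_\alpha$ along $c_i$. Then $t_i\to0$, and
\begin{gather}
m_i^2|\Theta_i|\to4\pi^2\lambda,\label{eq:twistlength}\\
(a-o(1))|t-t_i|\leq x_\alpha(c_i(t))\leq m_i+(a+o(1))|t-t_i|.\label{eq:cone}
\end{gather}
The left inequality holds uniformly in $t$, and the right one holds when $t\to0$.
\end{thm}

\begin{lem}\label{lem:integral}
Let $c\colon I\to\Teich(S)$ be a geodesic segment on which $x_\alpha\leq x_0$, with equality at an endpoint. If $m$ is the minimum of $x_\alpha$ on $c$, then
\[ \int_I x_\alpha(c(t))^{-3}\,dt\leq Ce^{C|I|}m^{-2}, \]
where $C$ depends only on $S$.
\end{lem}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Closed billiards}\label{sec:billiards}
%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we define closed billiards by Fermat's principle. We then bound the pinching rate, and show that a path which pinches many curves can be tightened to a closed billiard with many reflections.

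\subsection{Reflections}
For a multicurve $\sigma$, let $d_\sigma(y,z)$ be the infimum of the lengths of paths from $y$ to $z$ that meet $H_\alpha$ for every $\alpha\in\sigma$.

\begin{lem}\label{lem:touch}
For every $T\in\tw(\sigma)$ we have $d(y,Tz)\leq d_\sigma(y,Tz)=d_\sigma(y,z)$. Suppose further that $y,z$ lie in a chart at $p$, that $\sigma\subset\sigma(p)$, and that all exponents of $T_i\in\tw(\sigma)$ tend to infinity in absolute value. Then $d(y,T_iz)\to d_\sigma(y,z)$.
\end{lem}
\begin{proof}
If a path meets $H_\alpha$, we may apply a power of $D_\alpha$ to the part of the path after the meeting point. The result is a path of the same length that meets the same sets $H_\beta$, $\beta\in\sigma$. This proves the first statement.

Both $d$ and $d_\sigma$ are $1$--Lipschitz in each variable, so for the second statement we may assume that $y,z\in\Teich(S)$. The geodesic $[y,T_iz]$ lies in the chart and has bounded length. For $\alpha\in\sigma$ the change in $\theta_\alpha$ along it is unbounded, so the minimum of $x_\alpha$ tends to zero by (\ref{eq:theta}). Adding short detours to the sets $H_\alpha$ gives $d_\sigma(y,T_iz)\leq d(y,T_iz)+o(1)$.
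\end{proof}

Let $y,z\neq p$ lie in a chart at $p$, and let $\sigma\subset\sigma(p)$. We say that the path $[y,p]\cup[p,z]$ is {\em $\sigma$--taut} if $d_\sigma(y,z)=d(y,p)+d(p,z)$. This property persists when $y$ and $z$ are moved toward $p$ along the path.

\begin{lem}\label{lem:taut}
If $[y,p]\cup[p,z]$ is $\sigma$--taut, then $\sigma(y)=\sigma(z)$ and $\sigma(p)=\sigma\cup\sigma(y)$. For $\alpha\in\sigma(p)\setminus\sigma(y)$, the one-sided derivatives of $x_\alpha$ along the path at $p$ are $-a$ and $a$, for some $a>0$.
\end{lem}
\begin{proof}
Choose points $y_i\to y$ and $z_i\to z$ in $\Teich(S)$ and in the chart, and choose $T_i$ as in Lemma~\ref{lem:touch}. The length of $c_i=[y_i,T_iz_i]$ tends to $d(y,p)+d(p,z)$. By the $\CAT(0)$ inequality, the uniform distance between $c_i$ and $[y,p]\cup[p,T_iz]$ tends to zero. For $\alpha\in\sigma(p)$ the function $x_\alpha$ is invariant under $T_i$, so $x_\alpha\circ c_i$ converges uniformly to the restriction of $x_\alpha$ to the given path.

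If the limit vanishes identically then $\alpha\in\sigma(y)\cap\sigma(z)$. Otherwise Theorem~\ref{thm:near} applies. It gives the statement about derivatives, and shows that $\alpha\notin\sigma(y)\cup\sigma(z)$ and that $\theta_\alpha(T_iz_i)-\theta_\alpha(y_i)$ is unbounded. Since $\theta_\alpha(y_i)$ and $\theta_\alpha(z_i)$ converge, we must have $\alpha\in\sigma$.
\end{proof}

\begin{definition}\label{def:billiard}
A {\em closed billiard} consists of a unit speed path $b\colon\mathbb R\to\oT$, a {\em length} $|b|>0$ and a {\em monodromy} $\phi\in\Mod(S)$, with $b(t+|b|)=\phi b(t)$. We require that $b$ leave $\Teich(S)$ at a nonempty discrete set of times $t_j$, $j\in\mathbb Z$, that it be geodesic on each {\em leg} $[t_j,t_{j+1}]$, and that it be $\sigma_j$--taut near each {\em corner} $t_j$, where $\sigma_j=\sigma(b(t_j))$.

We arrange that $t_0<0<t_1<\cdots<t_l<|b|<t_{l+1}$. A {\em reflection} is a pair $(j,\alpha)$ with $\alpha\in\sigma_j$, and its {\em normal speed} $a_{j,\alpha}$ is the number $a$ from Lemma~\ref{lem:taut}. The number of reflections in a period is $k(b)=|\sigma_1|+\cdots+|\sigma_l|$.
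\end{definition}

\subsection{The pinching rate}

\begin{prop}\label{prop:rate}
The function $\pin$ is finite, and $\sqrt\xi/14\leq\kappa\leq\sqrt\xi/6$.
\end{prop}
\begin{proof}
Put $\ell_1=2\sinh^{-1}1$ and $x_1=\sqrt{2\pi\ell_1}$. Suppose that $\ell_\alpha(X)<\ell_1$, and uniformize $X$ so that $\alpha$ corresponds to $z\mapsto e^{\ell_\alpha}z$. The region $\pi/4\leq\arg z\leq3\pi/4$ covers an embedded collar $A_\alpha$, and the collars of distinct such curves are disjoint \cite{Bus}. A tangent vector at $X$ is a harmonic Beltrami differential $\mu=\overline\varphi\,(\mathrm{Im}\,z)^2$, with $|\mu|_{\rm WP}^2=\int_X|\mu|^2$. Let $\varphi_0$ be the constant Fourier coefficient of $z^2\varphi(z)$. Gardiner's formula (see \cite[\S2]{Wol08}) and Bessel's inequality give
\begin{gather*}
d\ell_\alpha(\mu)=\frac2\pi\,\mathrm{Re}\int_{1<|z|<e^{\ell_\alpha}}\frac{\mu}{z^2}=\ell_\alpha\,\mathrm{Re}\,\varphi_0,\\
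\int_{A_\alpha}|\mu|^2\geq|\varphi_0|^2\ell_\alpha\int_{\pi/4}^{3\pi/4}\sin^2\vartheta\,d\vartheta=\frac{\pi+2}{4}|\varphi_0|^2\ell_\alpha.
\end{gather*}
Thus $dx_\alpha(\mu)^2\leq\frac{2\pi}{\pi+2}\int_{A_\alpha}|\mu|^2$. There are at most $\xi$ collars. By the Cauchy-Schwarz inequality, the map $X\mapsto(\min\{x_\alpha(X),x_1\})_\alpha$ is Lipschitz for the $\ell^1$ distance, with constant $\sqrt{2\pi\xi/(\pi+2)}$. The same then holds on the completion.

If a path pinches $\alpha$, and $x_\alpha\geq x_1$ at both endpoints, then the $\alpha$--coordinate has variation at least $2x_1$. Since $2x_1>6.65$ and $\sqrt{2\pi/(\pi+2)}<1.106$, we get $\pin(L)\leq2\xi+L\sqrt\xi/6$.

For the lower bound, some stratum is a product of $r=\lfloor(\xi+1)/2\rfloor$ Teichm\"uller spaces of once-punctured tori and four-punctured spheres \cite{BF}. In each factor, two minimally intersecting curves have length at most $2\ell_1$ at a common point, namely a square torus or square pillowcase. By (\ref{eq:distance}), the two corresponding noded surfaces are at distance at most $2\sqrt{4\pi\ell_1}<9.5$. Follow an infinite embedded path of the Farey graph in all factors at once. Each step pinches $r$ new curves and has length less than $9.5\sqrt r$. Hence $\kappa\geq\sqrt r/9.5\geq\sqrt\xi/14$.
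\end{proof}

\begin{prop}\label{prop:closing}
There is $C=C(S)$ such that for every $L>0$ some closed billiard $b$ has $|b|\leq2L+C$ and $k(b)\geq2\pin(L)-2\xi$.
\end{prop}
\begin{proof}
Take a path of length at most $L$ that pinches $\pin(L)$ curves. Fix $\xi+1$ pants decompositions, no two of which share a curve. By cocompactness, every point is within a uniform distance of all the corresponding maximally noded surfaces, after these are moved by one mapping class. So there are maximally noded surfaces $p_-$ and $p_+$, uniformly close to the two ends of the path, whose pants decompositions $P_-$ and $P_+$ share no curve. Let $\mathcal A$ be the set of pinched curves outside $P_-\cup P_+$.

Among the paths from $p_-$ to $p_+$ that meet $H_\alpha$ for all $\alpha\in\mathcal A$, there is a shortest one $c$. Indeed, for each ordering of $\mathcal A$, the length of a polygon with vertices in the $H_\alpha$ is a continuous convex function on the complete $\CAT(0)$ space $\prod H_\alpha$. It has bounded sublevel sets, and so it has a minimum \cite[\S2.2]{Bac}. The length of $c$ is at most $L+C$.

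These vertices differ from $p_\pm$. Merge consecutive vertices that coincide, and label each resulting vertex by the set $\sigma\subset\mathcal A$ of curves assigned to it. By minimality $c$ is $\sigma$--taut there. By Lemma~\ref{lem:taut} and non-refraction, the interiors of all edges of $c$ lie in one stratum $\cS(\tau)$. The first and last edges show that $\tau\subset P_-\cap P_+=\emptyset$. By the same lemma, a vertex labeled $\sigma$ lies in $\cS(\sigma)$.

Let $b$ traverse $c$ back and forth, with trivial monodromy. It has $2|\mathcal A|+2\xi\geq2\pin(L)-2\xi$ reflections, and it remains to check that it is taut at $p_\pm$. The logarithm map from $\oT$ to the tangent cone at $p_\pm$ is $1$--Lipschitz and preserves distance from $p_\pm$. It sends a loop at $y$ that meets all $H_\alpha$, $\alpha\in P_\pm$, to a loop in the orthant that meets every coordinate hyperplane. Reflecting in these hyperplanes unfolds the loop to a path from $\log y$ to $-\log y$. Its length is therefore at least $2d(y,p_\pm)$, as required.
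\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Limits of closed geodesics}\label{sec:limits}
%%%%%%%%%%%%%%%%%%%%%%%%%

We first show that high twisting at the corners of a closed billiard produces closed geodesics, and then that every infinite family of closed geodesics of bounded length has a subfamily of this form. The section ends with the proof of Theorem~\ref{thm:formula}.

\subsection{Dehn filling}
Let $b$ be a closed billiard and let $q\geq1$. Choose $T_j\in\tw(\sigma_j)$ for $1\leq j\leq ql$, and extend to all $j\in\mathbb Z$ by $T_{j+ql}=\phi^qT_j\phi^{-q}$. Let $\bn=(n_{j,\alpha})\in\mathbb Z^{qk(b)}$ be the vector of exponents. Define $G_j$ by $G_0=1$ and $G_j=G_{j-1}T_j$, and set
\[ b_\bn(t)=G_jb(t)\quad\text{for }t\in[t_j,t_{j+1}],\qquad f_\bn=G_{ql}\phi^q. \]
Since $T_j$ fixes $b(t_j)$, the path $b_\bn$ is continuous. It satisfies $b_\bn(t+q|b|)=f_\bn b_\bn(t)$. When $q=1$ we call $f_\bn$ a {\em Dehn filling} of $b$.

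In the next theorem $o(1)$ tends to zero as $\min|n_{j,\alpha}|\to\infty$, at a rate that depends on $b$ but not on $q$. It extends the analysis of the family $D_\alpha^e\rho$ in \cite[\S4]{BLMR}.

\begin{thm}\label{thm:filling}
For every closed billiard $b$ there are $N_b,C_b,\ep_b>0$ such that the following hold for all $q$, whenever $\min|n_{j,\alpha}|\geq N_b$.
\begin{enumerate}[(1)]
\item The class $f_\bn$ is pseudo-Anosov, its axis is at Hausdorff distance $o(1)$ from $b_\bn$, and $q(|b|-o(1))\leq\|f_\bn\|<q|b|$.
\item The curves that become shorter than $\ep_b$ on the axis are among the curves $G_j\alpha$, where $j\in\mathbb Z$ and $\alpha\in\sigma_j$. These curves are distinct, and the least length of $G_j\alpha$ on the axis is $(2\pi\lambda+o(1))/|n_{j,\alpha}|$.
\item For fixed $q$, at most $C_bq$ vectors $\bn$ give the same conjugacy class.
\end{enumerate}
\end{thm}
\begin{proof}
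Fix $\eta>0$ so small that the {\em windows} $[t_j-\eta,t_j+\eta]$ are disjoint, miss $0$, and are mapped by $b$ to taut paths in the interiors of charts. There are only finitely many windows and legs up to the action of $\phi$, which accounts for the uniformity in what follows. By Lemma~\ref{lem:touch} and the $\CAT(0)$ inequality, on each window $b_\bn$ is within $o(1)$ of the geodesic with the same endpoints.

Let $A$ be an axis or a fixed point of $f_\bn$, and let $F(t)=d(b_\bn(t),A)$. This function is periodic and is convex on each leg, so it attains its maximum $M$ at a corner $t_j$. Convexity of $d(\cdot,A)$ across the window gives $F(t_j+\eta)\geq M-o(1)$. Convexity on the leg then gives
\begin{equation}\label{eq:flat}
F\geq M-o(1)\quad\text{on }[t_j+\eta,t_{j+1}].
\end{equation}

We claim that $M=o(1)$. If not, take a sequence of counterexamples with $M$ bounded below, and translate them so that the leg in (\ref{eq:flat}) is a fixed one. Choose a segment $[y_0,y_1]$ in the interior of the part of the leg where (\ref{eq:flat}) holds. Choose $r>0$ less than half the lower bound for $M$, and less than the distance from the segment to the ends of this part. We also require that the closed $r$--neighborhood of the segment be a compact subset of $\Teich(S)$.

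Move $y_0$ and $y_1$ a distance $r$ toward $A$, to points $y_0'$ and $y_1'$. The segment $[y_0',y_1']$ lies within $M-r$ of $A$. By (\ref{eq:flat}), its midpoint is at distance at least $r-o(1)$ from the midpoint of $[y_0,y_1]$. Pass to a limit of the segments $[y_0',y_1']$. The distance between the two affinely parametrized segments is convex, equals $r$ at the ends, and is at least $r$ in the middle, so it is constant. As the curvature is negative, the two segments lie on one geodesic. Thus $y_0'$ converges to a point of the leg at which (\ref{eq:flat}) holds. This contradicts $d(y_0',A)\leq M-r$, and proves the claim.

It follows that $A$ is not a point and that it meets $\Teich(S)$. By non-refraction it lies in $\Teich(S)$, so $f_\bn$ is pseudo-Anosov. Let $\psi(t)$ be the arc length coordinate of the point of $A$ nearest to $b_\bn(t)$. On each leg and on each window we have $|\psi(t')-\psi(t)|=|t'-t|+o(1)$. Adjacent legs and windows overlap in intervals of length $\eta$, so for one orientation of $A$ we have
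\begin{equation}\label{eq:psi}
\psi(t')-\psi(t)=t'-t+o(1)
\end{equation}
on all of them. By convexity, each leg and each window of $b_\bn$ is uniformly within $o(1)$ of the corresponding segment of $A$. This gives the Hausdorff bound and the lower bound on $\|f_\bn\|$. The point $b_\bn(t_1)$ is moved at most $q|b|$ by $f_\bn$ and does not lie on the axis, so $\|f_\bn\|<q|b|$. This proves (1).

Outside the windows $A$ stays in a fixed thick part. In the $j$th window only the curves $G_j\alpha=G_{j-1}\alpha$, $\alpha\in\sigma_j$, can be short, by Theorem~\ref{thm:charts}(1). Along the corresponding segment of $G_{j-1}^{-1}A$, the coordinate $\theta_\alpha$ changes by $n_{j,\alpha}+O(1)$. Since $\ell_\alpha=x_\alpha^2/2\pi$, the formula for the least length follows from (\ref{eq:twistlength}). The minimum occurs in the interior of the window. By strict convexity it is the unique minimum on $A$, and so different windows give different curves. This proves (2).

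Suppose that $f_\bn=f_{\bn'}$, and let $j\geq1$ be the first index with $T_j\neq T_j'$. The paths $b_\bn$ and $b_{\bn'}$ agree on $[0,t_j]$ and follow the same oriented axis. By (\ref{eq:psi}), $d(T_jy,T_j'y)=o(1)$ for $y=b(t_j+\eta)$. This is impossible, because $\tw(\sigma_j)$ acts freely and properly discontinuously on $\Teich(S)$. So $\bn\mapsto f_\bn$ is injective.

Finally, suppose that $gf_\bn g^{-1}=f_{\bn'}$. Then $g^{-1}b(0)$ is within $o(1)$ of $A$. After multiplying $g$ by a power of $f_\bn$, it is within $o(1)$ of a fixed segment of $A$ of length $q|b|$. The orbit of $b(0)$ is uniformly discrete and has finite stabilizers, so there are at most $C_bq$ possibilities for $g$. This proves (3).
\end{proof}

\subsection{Compactness}
The next theorem is a periodic form of the Geodesic Limit Theorem of \cite[Proposition 23]{Wol03} and \cite[\S4]{Mod}. We include a proof, since we need the limit to be taut and its legs to lie in $\Teich(S)$.

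\begin{thm}\label{thm:compact}
Let $f_i$ be pairwise nonconjugate pseudo-Anosov classes with $\|f_i\|\to L<\infty$. After passing to a subsequence and conjugating, the $f_i$ are Dehn fillings of one closed billiard of length $L$, and all of the exponents tend to infinity in absolute value.
\end{thm}
\begin{proof}
Let $c_i$ be the axis of $f_i$. After conjugating we may assume that $c_i(0)\to p$. If $L=0$ then $f_ip\to p$, so $f_i$ fixes $p$ for large $i$ by Theorem~\ref{thm:charts}(2). This is impossible, so $L>0$. We may assume that the projections of the $c_i$ to $\oT/\Mod(S)$ converge locally uniformly to a path $\bar c$ of period $L$.

We first work near one time $t$. Translate so that $c_i(t)\to p$, and let $\eta$ be less than the radius of a chart at $p$. Sectors have compact closure. So after passing to a subsequence and translating by $\tw(\sigma(p))$, there are $T_i\in\tw(\sigma(p))$ with
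\[ c_i(t-\eta)\to y,\qquad T_i^{-1}c_i(t+\eta)\to z. \]
Absorbing constant exponents into $z$, we may assume that each exponent of $T_i$ is zero or tends to infinity in absolute value. Let $\sigma$ be the set of curves of the second kind. Since $d(y,p)=d(p,z)=\eta$ and $c_i$ is a geodesic, Lemma~\ref{lem:touch} shows that $[y,p]\cup[p,z]$ is $\sigma$--taut. By Lemma~\ref{lem:taut},
\begin{equation}\label{eq:local}
\sigma(y)=\sigma(z),\qquad\sigma(p)=\sigma\cup\sigma(y).
\end{equation}
Moreover, $c_i\to[y,p]$ on $[t-\eta,t]$, and $T_i^{-1}c_i\to[p,z]$ on $[t,t+\eta]$.

It follows that the number of nodes of $\bar c(t)$ is a constant $\nu$ outside a discrete set of exceptional times. Shift time so that $0$ is not exceptional. By (\ref{eq:local}), the curves whose lengths tend to zero just before any time $t$ are the same as those whose lengths tend to zero just after it. Cover $[0,L]$ by finitely many of the intervals above. We find that the $\nu$ shortest curves at $c_i(0)$ are also the $\nu$ shortest curves at $c_i(\|f_i\|)=f_ic_i(0)$, so $f_i$ permutes them. As $f_i$ is pseudo-Anosov, $\nu=0$.

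Let $0<t_1<\cdots<t_l<L$ be the exceptional times, and conjugate so that the vectors $\dot c_i(0)$ converge. On $[0,t_1]$ the $c_i$ converge to a geodesic $b$, which lies in $\Teich(S)$ before time $t_1$. Let $\sigma_1=\sigma(b(t_1))$. The local argument and (\ref{eq:local}) give $T_{1,i}\in\tw(\sigma_1)$, with all exponents unbounded, such that $T_{1,i}^{-1}c_i$ converges just after $t_1$. It therefore converges on $[t_1,t_2]$, and this extends $b$ across a $\sigma_1$--taut corner.

Continuing in this way, we obtain $G_i=T_{1,i}\cdots T_{l,i}$ such that $G_i^{-1}c_i$ converges to $b$ near time $L$. The element $G_i^{-1}f_i$ takes $\dot c_i(0)$ to $G_i^{-1}\dot c_i(\|f_i\|)$, and both sequences of vectors converge. By proper discontinuity we may assume that $G_i^{-1}f_i$ is a constant $\phi$, and then $\phi$ takes $\dot b(0)$ to $\dot b(L)$. Since the $f_i$ are distinct, $l\geq1$. Thus $b$ extends to a closed billiard with monodromy $\phi$, and $f_i=G_i\phi$.
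\end{proof}

\subsection{Proof of Theorem~\ref{thm:formula}}
We fix $b$, take $q=1$, and let $\mu=\max|n_{j,\alpha}|^{-1/2}$. We compare the axis with $b_\bn$ at scale $R\mu$ near the corners, where $R$ is large. Implied constants depend on $b$ but not on $R$. We write $\varepsilon(R)$ for any quantity that tends to zero when first $\mu\to0$ and then $R\to\infty$. At the corner $t_j$ we abbreviate $n_{j,\alpha}$ and $a_{j,\alpha}$ to $n_\alpha$ and $a_\alpha$.

\begin{lem}\label{lem:saving}
Let $\sigma\subset\sigma_j$, and let $y$ and $z$ tend to $b(t_j)$ as $\mu\to0$. Let $w$ be either $d(y,z)$ or $d_\sigma(y,z)$, and assume that $2R\mu\leq w\leq2\xi R\mu$. Suppose that for each $\alpha\in\sigma$,
\begin{gather*}
x_\alpha(y),\,x_\alpha(z)\geq a_\alpha R\mu/2,\qquad x_\alpha(y)+x_\alpha(z)=a_\alpha w+O(\mu),\\
|\theta_\alpha(z)-\theta_\alpha(y)|=|n_\alpha|+O(R^{-2}\mu^{-2}).
\end{gather*}
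Then
\[ d_\sigma(y,z)-d(y,z)=4\pi\lambda^{3/2}\sum_{\alpha\in\sigma}a_\alpha|n_\alpha|^{-1/2}+\varepsilon(R)\mu. \]
\end{lem}
\begin{proof}
Both distances are $O(R\mu)$. By Theorem~\ref{thm:charts}(3) we may compute them in the product metric, with an error $o(\mu)$ for fixed $R$. Let $d_\alpha$ be the distance in the horn of $\alpha$, let $e_\alpha=\hat x_\alpha(y)+\hat x_\alpha(z)$ be the length of the path through its tip, and let $\rho$ be the distance in the product of the remaining factors. Then
\[ d^2=\rho^2+\sum_{\alpha\in\sigma}d_\alpha^2,\qquad d_\sigma^2=\rho^2+\sum_{\alpha\in\sigma}e_\alpha^2. \]
Since $|n_\alpha|\geq\mu^{-2}$, formula (\ref{eq:horn}) gives $e_\alpha-d_\alpha=4\pi\lambda^{3/2}|n_\alpha|^{-1/2}+\varepsilon(R)\mu$. In particular $d$ and $d_\sigma$ are both $w+O(\mu)$. Therefore
\[ d_\sigma-d=\sum_{\alpha\in\sigma}(e_\alpha-d_\alpha)\frac{e_\alpha+d_\alpha}{d_\sigma+d}=\sum_{\alpha\in\sigma}(e_\alpha-d_\alpha)\big(a_\alpha+O(1/R)\big).\qedhere \]
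\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Let $\Delta=4\pi\lambda^{3/2}\sum a_{j,\alpha}|n_{j,\alpha}|^{-1/2}$, summed over one period. Since $\Delta\asymp\mu$, it suffices to prove that $|b|-\|f_\bn\|=\Delta+\varepsilon(R)\mu$.

First take $y=b(t_j-R\mu)$, $z=T_jb(t_j+R\mu)$ and $\sigma=\sigma_j$. By tautness and Lemma~\ref{lem:touch}, $d_\sigma(y,z)=2R\mu$. The hypotheses on $x_\alpha$ hold by the definition of $a_\alpha$. The hypothesis on $\theta_\alpha$ follows by integrating (\ref{eq:theta}) along the two legs, on which $x_\alpha\geq a_\alpha|t-t_j|$ within the window. Replace this part of $b_\bn$ by a geodesic at every corner. The result is an $f_\bn$--invariant path, and Lemma~\ref{lem:saving} gives
\[ \|f_\bn\|\leq|b|-\Delta+\varepsilon(R)\mu. \]

For the reverse inequality, translate the $j$th window of the axis by $G_{j-1}^{-1}$. For each $\alpha\in\sigma_j$ take the interval of radius $R\mu$ about the time at which $x_\alpha$ is least, and merge those intervals that meet. Each merged interval has endpoints $y,z$ and carries a subset $\sigma\subset\sigma_j$. The minima of the $x_\alpha$ are $O(\mu)$ by (\ref{eq:twistlength}). Thus (\ref{eq:cone}) and (\ref{eq:theta}) give the hypotheses of Lemma~\ref{lem:saving}, now with $w=d(y,z)$. Replace each merged interval by a nearly shortest path that meets the corresponding sets $H_\alpha$. One period of the new path has length $\|f_\bn\|+\Delta+\varepsilon(R)\mu$.

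Let $Y_j$ be a point of the axis between windows $j$ and $j+1$, with $Y_l=f_\bn Y_0$, and put $y_j=G_j^{-1}Y_j$. Then $y_l=\phi y_0$. By Lemma~\ref{lem:touch}, for any other vector $\bn'$ with multitwists $T_j'$, the length of the new path from $Y_0$ to $Y_l$ is at least
\[ \sum_{j=1}^ld_{\sigma_j}(y_{j-1},T_jy_j)\geq\sum_{j=1}^ld(y_{j-1},T_j'y_j)\geq d(y_0,f_{\bn'}y_0)\geq\|f_{\bn'}\|. \]
Let the entries of $\bn'$ tend to infinity. By Theorem~\ref{thm:filling}(1) we obtain $\|f_\bn\|+\Delta+\varepsilon(R)\mu\geq|b|$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The case of bounded length}\label{sec:bounded}
%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove Theorem~\ref{thm:bounded}. We define $k(L)$ to be the largest value of $k(b)$ over closed billiards with $|b|\leq L$, and we set $k(L)=0$ if there are none.

\begin{lem}\label{lem:k}
There is $C=C(S)$ such that $\kappa L-C\leq k(L)\leq\kappa L$ for all $L>0$. In particular, $\sup_bk(b)/|b|=\kappa$.
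\end{lem}
\begin{proof}
By Theorem~\ref{thm:filling}(2), a path $b_\bn$ with large exponents pinches $qk(b)$ distinct curves in time $q|b|$. Thus $qk(b)\leq\pin(q|b|)$ for all $q$, and so $k(b)\leq\kappa|b|$. The lower bound follows from Proposition~\ref{prop:closing}, since $\pin(L)\geq\kappa L$.
\end{proof}

\subsection{The count}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}(1)]
The Dehn fillings of a closed billiard depend only on the data $(\sigma_1,\ldots,\sigma_l,\phi)$, and there are countably many such data. For each one that comes from a closed billiard of length at most $L$, fix such a billiard $b$. Let $\mathcal F_b$ be the set of conjugacy classes of its fillings with $\min|n_{j,\alpha}|\geq N_b$.

We claim that finitely many of the sets $\mathcal F_b$ contain all but finitely many closed geodesics of length at most $L$. Otherwise, enumerate the sets, and choose distinct closed geodesics of length at most $L$ so that the $i$th one avoids the first $i$ sets. By Theorem~\ref{thm:compact}, infinitely many of them lie in a single $\mathcal F_b$, which is a contradiction.

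By Theorem~\ref{thm:filling}(2), an $\ep$--thick member of $\mathcal F_b$ has all exponents at most $C/\ep$ in absolute value. Hence $N(L,\ep)\leq C\ep^{-k(L)}$.

If $k(L)=0$, the lower bound says only that $N(L,\ep)\geq1$ for small $\ep$, which holds by hypothesis. Otherwise choose $b$ with $|b|\leq L$ and $k(b)=k(L)$. Increasing $N_b$ if necessary, Theorem~\ref{thm:filling} shows that for $\ep<\ep_b$ every vector with
\begin{equation}\label{eq:range}
N_b\leq|n_{j,\alpha}|\leq\pi\lambda/\ep
\end{equation}
gives an $\ep$--thick closed geodesic. For $q=1$ this geodesic has length less than $L$, and arises from at most $C_b$ vectors. So $N(L,\ep)\geq\ep^{-k(L)}/C$ for small $\ep$.
\end{proof}

\subsection{The length spectrum}
Let $\Lambda\subset\mathbb R$ be the set of lengths of closed geodesics. For $j\geq1$ let $\Lambda_j$ be the set of lengths of closed billiards with $k(b)\geq j$.

\begin{prop}\label{prop:derived}
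For every $j\geq1$, the $j$th derived set of $\Lambda$ is $\Lambda_j$.
\end{prop}
\begin{proof}
The case $j=1$ follows from Theorems~\ref{thm:filling}(1) and~\ref{thm:compact}. It remains to show that the set of accumulation points of $\Lambda_j$ is $\Lambda_{j+1}$.

Let $b$ have $k\geq j+1$ reflections. Fix one exponent $n$ to be large, and let the other exponents tend to infinity. By Theorem~\ref{thm:compact}, a subsequence of these fillings consists, up to conjugacy, of fillings of a closed billiard $b'$ with all exponents unbounded. Exactly $k-1$ orbits of curves under $\langle f_\bn\rangle$ have least length tending to zero, so $k(b')=k-1$ by Theorem~\ref{thm:filling}(2). By Theorem~\ref{thm:formula}, $|b|-|b'|\asymp|n|^{-1/2}$. Letting $n\to\infty$ shows that $|b|$ is an accumulation point of $\Lambda_j$.

Conversely, suppose that $k(b_i)\geq j$ and $|b_i|\to L$, with $|b_i|\neq L$. Put $\delta_i=\big||b_i|-L\big|/i$. Choose pairwise nonconjugate fillings $f_i$ of $b_i$, with $\|f_i\|$ within $\delta_i$ of $|b_i|$, such that at least $j$ orbits of curves become shorter than $\delta_i^2$ on the axis. By Theorem~\ref{thm:compact} we may assume that the $f_i$ are fillings of one closed billiard $b$ of length $L$. By Theorem~\ref{thm:filling}(2), $k(b)\geq j$. If $k(b)=j$, then every exponent of $f_i$ as a filling of $b$ has absolute value at least $\delta_i^{-2}/C$. Theorem~\ref{thm:formula} then gives $L-\|f_i\|=O(\delta_i)$. Hence $\big||b_i|-L\big|=O(\delta_i)$, contrary to the choice of $\delta_i$. Therefore $L\in\Lambda_{j+1}$.
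\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}(2)]
Suppose that an infinite sequence of distinct closed geodesics has nonincreasing lengths. By Theorems~\ref{thm:compact} and~\ref{thm:filling}(1), infinitely many of the lengths are strictly less than their limit, which is absurd. So $\Lambda$ is well ordered and multiplicities are finite.

The closure $\overline\Lambda$ is then also well ordered, and its increasing enumeration is a homeomorphism from an ordinal. For $j\geq1$, the $j$th derived set of an ordinal consists of the nonzero multiples of $\omega^j$ in it. Let $k=k(L)$. Since $[0,L]$ misses $\Lambda_{k+1}$, Proposition~\ref{prop:derived} shows that the compact set $\overline\Lambda\cap[0,L]$ has order type less than $\omega^{k+1}$. If $k\geq1$, this set contains a point of $\Lambda_k$, and hence contains the point with index $\omega^k$. The isolated points before that point belong to $\Lambda$ and have order type $\omega^k$. If $k=0$, the lower bound says only that $\Lambda\cap[0,L]$ is nonempty.
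\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The case of large length}\label{sec:entropy}
%%%%%%%%%%%%%%%%%%%%%%%%%

Here we prove Theorem~\ref{thm:entropy}. We first reduce it to an upper bound for an orbit count, and then prove that bound by coding thick geodesics.

\subsection{Growth rates}
By cocompactness there is a finite family of charts such that the translates of the concentric balls of half the radius cover $\oT$. Let $r$ be the least of the half radii. For $U$ in the family, let $Q(U)$ be the part of $\Sigma(U)$ in the closed ball of half the radius, and let $Q$ be the union of the sets $Q(U)$. Then $Q$ meets every orbit in $\Teich(S)$, and its $\ep$--thick part is compact.

Let $B(L,\ep)$ be the number of $g\in\Mod(S)$ for which some biinfinite $\ep$--thick geodesic $c$ has $c(0)\in Q$ and $c(t)\in gQ$ for some $t\in[0,L]$. Every $\ep$--thick closed geodesic of length at most $L$ has a representative $g$ of this kind, so $N(L,\ep)\leq B(L,\ep)$. The next lemma is Manning's argument \cite{Man}.

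\begin{lem}\label{lem:manning}
For small $\ep$, we have $h(\ep)=\limsup_{L\to\infty}\frac1L\log B(L,\ep)$.
\end{lem}
\begin{proof}
Entropy is unchanged by passing to a finite manifold cover of $\cM(S)$, and we work in such a cover. Cover the $\ep$--thick part of $Q$ by finitely many small balls. Suppose that two thick geodesics start in the same ball, and lie in the same translate of a ball at time $L+1$. By convexity they are close throughout $[0,L+1]$, so their velocities are close on $[0,L]$. Hence, at every scale, there are spanning sets of size at most $CB(L+1,\ep)$, with $C$ independent of $L$.

Conversely, if two orbits stay much closer than the injectivity radius of the thick part during $[0,L]$, then so do suitable lifts. A thin neighborhood of a thick segment of length $L$ meets $O(L+1)$ translates of the thick part of $Q$. So each element of a spanning set at a small scale accounts for $O(L+1)$ of the elements counted by $B(L,\ep)$.
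\end{proof}

\begin{thm}\label{thm:upper}
For every $\kappa'>\kappa$ there is $C=C(S,\kappa')$ such that, for all small $\ep$,
\[ \limsup_{L\to\infty}\frac{\log B(L,\ep)}{L}\leq\kappa'\log(1/\ep)+C. \]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:entropy} assuming Theorem~\ref{thm:upper}]
The bounds on $\kappa$ are in Proposition~\ref{prop:rate}. Let $b$ be a closed billiard. For small $\ep$ and every $q$, each vector $\bn\in\mathbb Z^{qk(b)}$ in the range (\ref{eq:range}) gives an $\ep$--thick closed geodesic of length less than $q|b|$. Each entry has at least $1/\ep$ allowed values, so by Theorem~\ref{thm:filling}(3),
\[ N(q|b|,\ep)\geq\frac{\ep^{-qk(b)}}{C_bq}. \]
Together with Lemma~\ref{lem:manning} and Theorem~\ref{thm:upper}, this gives
\begin{align*}
\frac{k(b)}{|b|}\log\frac1\ep&\leq\liminf_{L\to\infty}\frac{\log N(L,\ep)}{L}\leq\limsup_{L\to\infty}\frac{\log N(L,\ep)}{L}\\
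&\leq h(\ep)\leq\kappa'\log\frac1\ep+C.
\end{align*}
By Lemma~\ref{lem:k}, both $k(b)/|b|$ and $\kappa'$ can be taken arbitrarily close to $\kappa$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
Let $L\geq1$ and $M=\lceil L/r\rceil$. Consider $g$, $c$ and $t$ as in the definition of $B(L,\ep)$. Divide $[0,t]$ into $M$ equal intervals $I_j=[s_j,s_{j+1}]$, $0\leq j<M$. Choose $g_j\in\Mod(S)$ and charts $U_j$ from our family so that $c(s_j)\in g_jQ(U_j)$, with $g_0=1$ and $g_M=g$. Let $\tau_j$ be the multicurve of the center of $U_j$.

The segment $g_j^{-1}c(I_j)$ lies in $U_j$. So there is $T_j\in\tw(\tau_j)$ such that $T_j^{-1}g_j^{-1}c(s_{j+1})\in\Sigma(U_j)$. By (\ref{eq:theta}), its exponents satisfy
\begin{equation}\label{eq:slot}
|n_{j,\alpha}|\leq1+C\int_{I_j}x_{g_j\alpha}(c(s))^{-3}\,ds.
\end{equation}
By Lemma~\ref{lem:sectors}, the elements $w_j=T_j^{-1}g_j^{-1}g_{j+1}$ lie in a finite set that is independent of $L$ and $\ep$. We have
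\begin{equation}\label{eq:word}
g=T_0w_0T_1w_1\cdots T_{M-1}w_{M-1}.
\end{equation}
We call a pair $(j,\alpha)$ with $\alpha\in\tau_j$ a {\em slot}, and we call $g_j\alpha$ the {\em curve} of the slot. There are at most $\xi M$ slots.

A curve that stays short for a long time may occupy many slots. The next lemma shows that only its total twisting needs to be recorded.

\begin{lem}\label{lem:collect}
The product (\ref{eq:word}) is unchanged if, for each curve, the exponents of all its slots are moved to its first slot.
\end{lem}
\begin{proof}
Suppose that $\gamma$ is the curve of slots in positions $j<j'$. By convexity, $x_\gamma\leq x_0$ on $I_j\cup\cdots\cup I_{j'}$. So for $j\leq i\leq j'$, the curve $\gamma_i=g_i^{-1}\gamma$ belongs to $\tau_i$ or is disjoint from it. Thus $D_{\gamma_i}$ commutes with all of $\tw(\tau_i)$. For $i<j'$ we also have $w_i\gamma_{i+1}=T_i^{-1}\gamma_i=\gamma_i$, and hence $w_iD_{\gamma_{i+1}}=D_{\gamma_i}w_i$. These relations move a power of $D_{\gamma_{j'}}$ in position $j'$ to the same power of $D_{\gamma_j}$ in position $j$. They hold whatever the exponents in the other slots may be, so the moves can be made one after another.
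\end{proof}

For each curve $\gamma$ of a slot, let $n_\gamma$ be its total exponent and $M_\gamma\geq1$ its number of slots. Let $J_\gamma\subset[0,t]$ be the interval on which $x_\gamma\leq x_0$, and let $\ell(\gamma)\in[\ep,1]$ be the least length of $\gamma$ on this interval.

\begin{lem}\label{lem:budget}
For every $\kappa_1>\kappa$ there is $C=C(S,\kappa_1)$ such that
\[ \sum_\gamma\log(1+|n_\gamma|)\leq A:=\big(\kappa_1\log(1/\ep)+C\big)L+C\log(L/\ep). \]
\end{lem}
\begin{proof}
At most $\xi$ curves have $x_\gamma\leq x_0$ at any one time. So $\sum|J_\gamma|\leq\xi L$, and at most $\xi$ curves have $J_\gamma=[0,t]$. For these, (\ref{eq:slot}) gives $|n_\gamma|\leq CL\ep^{-3/2}$. For every other curve, $x_\gamma=x_0$ at an endpoint of $J_\gamma$. Then (\ref{eq:slot}) and Lemma~\ref{lem:integral} give
\[ \log(1+|n_\gamma|)\leq\log\frac1{\ell(\gamma)}+C(M_\gamma+|J_\gamma|). \]
As $\sum M_\gamma\leq\xi M$, it remains to bound $\sum\log(1/\ell(\gamma))$.

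Fix $\kappa_0\in(\kappa,\kappa_1)$, so that $\pin(s)\leq\kappa_0s+C$ for all $s$. Fix $\delta>0$ so small that $1-2\kappa_0\sqrt{2\pi\delta}\geq\kappa_0/\kappa_1$, and let $k$ be the number of curves with $\ell(\gamma)\leq\delta$. By (\ref{eq:distance}), adding detours to $c|_{[0,t]}$ produces a path of length at most $L+2k\sqrt{2\pi\delta}$ that pinches all of them. Hence
\[ k\leq\kappa_0\big(L+2k\sqrt{2\pi\delta}\big)+C, \]
and so $k\leq\kappa_1L+C$. Each of these curves contributes at most $\log(1/\ep)$ to the sum. Each of the remaining curves, of which there are at most $\xi M$, contributes at most $\log(1/\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Choose $\kappa_1\in(\kappa,\kappa')$, and put $s=\kappa'/\kappa_1>1$. By Lemmas~\ref{lem:collect} and~\ref{lem:budget}, $g$ is determined by two pieces of data. The first is the sequence $(U_j,w_j)_{0\leq j<M}$, for which there are at most $C^M$ choices. The second is an integer vector with at most $\xi M$ entries $n$, satisfying $\sum\log(1+|n|)\leq A$. Each such vector has $\prod(1+|n|)^{-s}\geq e^{-sA}$, so their number is at most
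\[ e^{sA}\Big(\sum_{n\in\mathbb Z}(1+|n|)^{-s}\Big)^{\xi M}. \]
The series converges, and $M\leq CL$. Therefore
\[ \log B(L,\ep)\leq\big(\kappa'\log(1/\ep)+C\big)L+C\log(L/\ep). \]
Dividing by $L$ and letting $L\to\infty$ completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix}
%%%%%%%%%%%%%%%%%%%%%%%%%

We now prove the two estimates stated at the end of Section~\ref{sec:background}. The use of (\ref{eq:ode}) and of Clairaut's relation to control geodesics near a stratum follows \cite{Wol08,BMW,BMMW}.

\subsection{The uniform estimate}

\begin{proof}[Proof of Lemma~\ref{lem:integral}]
At an endpoint $E\geq x_0^2$, so (\ref{eq:energy}) gives $E\geq E_0:=x_0^2e^{-C|I|}$ on all of $I$. By convexity the set where $x^2\leq E_0/3$ is an interval, and on it $(x^2)''\geq E_0$. If this interval is nonempty, it contains the time $t_0$ at which $x$ is least, and $x^2\geq m^2+E_0(t-t_0)^2/2$ there. Hence
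\[ \int_Ix^{-3}dt\leq|I|\Big(\frac3{E_0}\Big)^{3/2}+\int_{\mathbb R}\frac{dt}{(m^2+E_0t^2/2)^{3/2}}=|I|\Big(\frac3{E_0}\Big)^{3/2}+\frac{2\sqrt2}{m^2\sqrt{E_0}}. \]
Since $m\leq1$, the lemma follows.
\end{proof}

\subsection{The asymptotic estimate}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
Write $x_i,u_i,v_i,E_i$ for the functions associated to $c_i$. Since $x$ is not identically zero, (\ref{eq:energy}) gives $E_i\geq E_0>0$ on the whole domain for large $i$. Thus $(x_i^2)''\geq E_0$ wherever $x_i^2\leq E_0/3$, and so the convex function $x$ vanishes only at $0$. It follows that $t_i\to0$, $m_i\to0$ and $u_i(t_i)=0$. The numbers $a_i=|v_i(t_i)|$ are bounded and satisfy $a_i^2\geq E_0-m_i^2$. Pass to a subsequence along which $a_i\to a>0$ and $v_i(t_i)$ has constant sign. We will see that $a$ is determined by $x$, so this loses nothing.

Rescale time by $t=t_i+m_is/a_i$. By (\ref{eq:ode}) and continuous dependence of solutions, the triple $(x_i/m_i,u_i/a_i,v_i/a_i)$ converges locally uniformly in $s$ to the solution of
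\[ X'=U,\qquad U'=3V^2/X,\qquad V'=-3UV/X \]
with initial value $(1,0,\pm1)$. The quantities $X^3V$ and $U^2+V^2$ are conserved, so $X$ is the function $\mathsf X$ of (\ref{eq:profile}).

Fix $R$. Since $\mathsf X(s)\geq|s|$, we have $x_i\geq(a-o(1))|t-t_i|$ for $|s|\leq R$. For $|s|\geq R$, convexity gives $|u_i|\geq a\mathsf X'(R)-o(1)$. As $\mathsf X'(R)\to1$ when $R\to\infty$, we obtain the left inequality in (\ref{eq:cone}). By (\ref{eq:energy}), $u_i^2\leq a_i^2+C|t-t_i|$, which gives the right inequality. In the limit,
\[ a|t|\leq x(t)\leq|t|\sqrt{a^2+C|t|}. \]
This proves the assertions about $x$, and shows that $x$ determines $a$.

It remains to prove (\ref{eq:twistlength}). For $|s|\leq R$ consider the paths
\[ \zeta_i(s)=\Big(\frac{\hat x_\alpha(c_i(t))}{m_i},\ m_i^2\big(\theta_\alpha(c_i(t))-\theta_\alpha(c_i(t_i))\big)\Big) \]
in $\mathbb V$. They are uniformly Lipschitz and stay in a compact set away from the tip. Along a subsequence they converge to a path $\zeta$ with first coordinate $\mathsf X$. We may also assume that the distances in the product of the other factors of the chart, divided by $m_i$, converge to a pseudometric $\rho$ on $[-R,R]$. The $c_i$ are WP geodesics, and these parts of them converge to $p$. So Theorem~\ref{thm:charts}(3) gives
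\[ d_{\mathbb V}(\zeta(s),\zeta(s'))^2+\rho(s,s')^2=(s-s')^2/a^2. \]
A geodesic in a metric product projects to a constant speed geodesic in each factor \cite[I.5.3]{BH}, so $\zeta$ is a constant speed geodesic. Its first coordinate is $\mathsf X$, so it has unit speed and satisfies (\ref{eq:profile}). Therefore $m_i^2$ times the absolute change in $\theta_\alpha$ over $|s|\leq R$ tends to $4\pi^2\int_{-R}^R\mathsf X^{-6}ds$.

By (\ref{eq:theta}) and (\ref{eq:cone}), the change in $\theta_\alpha$ over $|s|\geq R$ is at most $C/(R^2m_i^2)$, with $C$ independent of $R$ and $i$. Letting $R\to\infty$ gives
\[ m_i^2|\Theta_i|\to4\pi^2\int_{\mathbb R}\mathsf X^{-6}ds=4\pi^2\lambda.\qedhere \]
\end{proof}

\end{document}
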